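\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\me}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}

\title{Distributed Lov\'asz Local Lemma with a fixed table of random bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on $n$-vertex graphs of bounded degree, the Lov\'asz Local Lemma with a polynomial criterion can be solved in the {\sf LOCAL} model deterministically in $O(\log n\,\log^* n)$ rounds, and with high probability in $O(\log\log n\,\log^* n)$ rounds. Both bounds are within a factor $O(\log^* n)$ of the known lower bounds, and so the conjecture of Chang and Pettie holds up to this factor. The previous upper bounds were roughly the squares of the lower bounds.

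The deterministic algorithm uses one table of random bits, fixed before the input is known. Every vertex picks an entry from its own row by $O(\log^* n)$ successive votes. We use the chosen entries to round fractional solutions of sparse linear systems, and we reduce the Local Lemma to boundedly many such roundings.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is about how far the vertices of a graph have to look in order to satisfy a system of local constraints. An \emph{instance} with parameters $d\ge 3$ and $p$ consists of a graph $G$ whose closed neighbourhoods $N[v]$ have at most $d$ elements, independent finite-valued random variables $\xi_v$, $v\in V(G)$, and events $A_v$ of probability at most $p$, where $A_v$ is determined by the variables $\xi_u$ with $u\in N[v]$. A \emph{solution} is a choice of values for which no $A_v$ occurs. If $\me d^2p\le 1$ then a solution exists, by the Lov\'asz Local Lemma (LLL).

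\begin{theorem}[Lov\'asz Local Lemma \cite{EL,Spencer}]\label{thm-lll}
Consider finitely many events, each determined by some of a family of independent variables. Suppose that each event has probability at most $p$ and shares variables with at most $D$ other events. If $\me p(D+1)\le 1$ then with positive probability none of the events occurs.
\end{theorem}

We want to find a solution in Linial's {\sf LOCAL} model \cite{Linial}. There the vertices have distinct identifiers, each vertex $v$ initially knows $A_v$ and the laws of its variables, and in one round every vertex may send an arbitrary message to each neighbour.

\begin{remark}
The distributed LLL is usually posed on the dependency graph of the events, with no condition on where the variables are located. To put it in the above form, give each variable to the event with the least identifier among those which contain it, and let $\xi_v$ be the tuple of variables given to $v$. A dependency graph of maximal degree $D$ then yields an instance with $d=D+1$.
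\end{remark}

Let $d$ be fixed and let $G$ have $n$ vertices. The algorithms of Moser and Tardos \cite{MT} and of Chung, Pettie and Su \cite{CPS} are randomised and use $O(\log^2 n)$ and $O(\log n)$ rounds respectively. Brandt et al.~\cite{Brandt} showed that randomised algorithms need $\Omega(\log\log n)$ rounds, and Chang, Kopelowitz and Pettie \cite{CKP} showed that deterministic ones need $\Omega(\log n)$ rounds. These lower bounds hold under every \emph{polynomial criterion} $p\le d^{-c}$, once $d$ is large. Chang and Pettie \cite{CP} conjectured that $O(\log\log n)$ randomised rounds suffice if $c$ is a large enough constant. The deterministic counterpart of their conjecture is the bound $O(\log n)$.

The best previous upper bounds combine the method of Fischer and Ghaffari \cite{FG} (see also \cite{GHMN}) with network decompositions \cite{RG,GG}. Up to lower order factors they are $(\log n)^2$ for deterministic and $(\log\log n)^2$ for randomised algorithms. Flin, Ghaffari, Halld\'orsson, Maus and Nolin \cite{Flin} recently obtained $(\log\log n)^{O(1)}$ randomised rounds for unbounded degrees.

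\paragraph{Main result.} We close the gap for bounded degrees up to the iterated logarithm $\log^* n$.

\begin{theorem}\label{thm-main}
For every fixed $d\ge 3$, instances with $p\le d^{-42}$ on graphs with at most $n$ vertices can be solved
\begin{enumerate}
\item[(a)] deterministically in $O(\log n\,\log^* n)$ rounds, and
\item[(b)] with probability at least $1-1/n$ in $O(\log\log n\,\log^* n)$ rounds.
\end{enumerate}
\end{theorem}

The implicit constants depend only on $d$. We do not know how to remove the factor $\log^* n$, and so the conjecture in its exact form remains open.

Our starting point is the work of Cs\'oka, Grabowski, M\'ath\'e, Pikhurko and Tyros \cite{CGMPT}. They showed that on graphs of subexponential growth a single small table of random bits can serve all the vertices, and they asked whether their ideas help with the problem above. On general graphs, prescribing the bits of each vertex in advance cannot work, because the instance can be tailored to them. We prescribe instead a very long list of candidates for each vertex, and we let the vertex choose. Theorem~\ref{thm-select} says that the choices can be made in $O(\log n\,\log^* n)$ rounds so that they avoid, in a fractional sense, any given family of unlikely patterns \textbf{of arbitrary size}. From this we deduce a rounding theorem for linear systems (Theorem~\ref{thm-round}), and then Theorem~\ref{thm-main}. The algorithm never computes a network decomposition. It only uses the law of a random one, and this law can be computed deterministically.

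\paragraph{Connections to complexity classes and to earlier techniques.} Chang and Pettie \cite{CP} proved that a locally checkable labelling problem on bounded-degree graphs which has a randomised algorithm with $o(\log n)$ rounds can be solved as fast as the LLL with any polynomial criterion. Theorem~\ref{thm-main} therefore shows that no such problem has randomised complexity which is both $\omega(\log\log n\,\log^* n)$ and $o(\log n)$.

Several ingredients of the proof are borrowed. Choosing from a fixed list, repeated $\log^* n$ times, is modelled on Linial's colour reduction \cite{Linial}. A union bound over all instances is used in \cite{CKP}. The random decomposition is that of Linial and Saks \cite{LS}, and averaging local solutions of a linear program over it is an idea of Kuhn, Moscibroda and Wattenhofer \cite{KMW}. Section~\ref{sec-round} uses Maurey's sampling argument and a walk in the cube of the kind familiar from discrepancy theory \cite{BF}. The freezing process of Section~\ref{sec-lll} goes back to Beck \cite{Beck} and to Molloy and Reed \cite{MR}, and was made distributed in \cite{FG}. Treating the failures of a randomised algorithm as a new instance of the LLL comes from \cite{CP,FG}; see also \cite{BY,Flin}.

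\section{Algorithm and the results}

\subsection{Notation and conventions}

We write $[k]=\{1,\dots,k\}$. The graph $G^r$ joins the vertices which are at distance at most $r$ in $G$. A set of vertices is \emph{connected} if it is non-empty and induces a connected subgraph. We use the standard fact that in a graph of maximal degree at most $\Delta$, a given vertex lies in at most $(\me\Delta)^k$ connected sets of size $k$.

Vertices are identified with their identifiers, which lie in $[I]$. In Theorem~\ref{thm-main} we have $I=n^{O(1)}$ as usual, but elsewhere $I\ge n$ is arbitrary. Components are handled separately, so $n$ only needs to bound the size of each component. The vertices know $n$, $I$ and the other numerical parameters. Local computation is free. Arbitrary choices are made by a fixed rule, so that vertices with the same information make the same choice.

\subsection{Description of the algorithm}\label{subsec-alg}

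Let $G$ be a graph of maximal degree at most $\Delta$, where $\Delta\ge3$. We need three notions.

\medskip\noindent(a) A \emph{pattern} with $b$ colours is a map $\sigma\colon S\to[b]$ with $\emptyset\ne S\subset[I]$. We put $|\sigma|:=|S|$. The \emph{weight} of a family $\A$ of patterns is
\[
W_\lambda(\A):=\max_{v}\sum_{\sigma\in\A:\ v\in\dom\sigma}(\lambda/b)^{|\sigma|}.
\]
We call $\A$ a \emph{colouring problem} on $G$ if the domains of its members are connected subsets of $V(G)$, and the members with domain $S$ are determined by the inputs of the vertices in $S$. There is no bound on the size of the domains. A colouring is \emph{$\A$-clean on $P$} if none of its restrictions to subsets of $P$ belongs to $\A$.

\medskip\noindent(b) A \emph{packing} is an assignment of numbers $\mu(P)\ge0$ to the non-empty sets $P\subset V(G)$ such that
\begin{equation}\label{eq-pack}
\sum_{P:\ P\cap Q\ne\emptyset}\mu(P)\le 1\qquad\text{for every clique $Q$ of $G$.}
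\end{equation}
Its \emph{members} are the sets with $\mu(P)>0$. Its \emph{diameter} is the largest distance in $G$ between two vertices of one member. It \emph{$\rho$-covers} $G$ if $\sum_{P\ni v}\mu(P)\ge\rho$ for every vertex $v$. Computing $\mu$ means that each $v$ learns $\mu(P)$ for all $P\ni v$.

\medskip\noindent(c) Let $\A$ be a family of patterns with $b$ colours, let $m$ be a positive integer and let $J:=m^3$. A \emph{table} on $S$ is a map $y\colon S\to[b]^J$, and its \emph{cells} are the pairs $(v,j)\in S\times[J]$. An \emph{occurrence} of $\sigma\in\A$ is a set of cells $\{(v,j_v):v\in\dom\sigma\}$ with $y(v)_{j_v}=\sigma(v)$ for all $v\in\dom\sigma$. Its \emph{support} is $\dom\sigma$. A \emph{crowd on $S$} is a family of pairwise disjoint occurrences which has at least $m|S|$ cells in total, and whose supports form a connected hypergraph with union $S$.

Let $\A^{(m)}$ consist of the tables on non-empty sets $S$ which have a crowd on $S$. This is a family of patterns with $b^J$ colours, and it depends only on $\A$ and $m$. If $\A$ is a colouring problem on $G$ then so is $\A^{(m)}$.

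\medskip
The input of the algorithm is a colouring problem $\A$ on $G$ with $b$ colours. For a large absolute constant $C$ we put
\[
m_0:=\lceil C\ln\Delta\rceil,\qquad m_{t+1}:=2^{\lfloor m_t/4\rfloor},\qquad \A_0:=\A,\qquad \A_{t+1}:=\A_t^{(m_t)}.
\]
Let $T$ be the least index with $m_T\ge I\cdot 2^{(b+1)^I}$, and note that $T=O(\log^*(Ib))$. For $t=T,T-1,\dots,0$ the algorithm computes a colouring $f_t$ and a packing $\mu_t$ such that
\begin{equation}\label{eq-inv}
\text{$f_t$ is $\A_t$-clean on every member of $\mu_t$.}
\end{equation}

The colouring $f_T$ is the fixed table of the title. It does not depend on the input, and it is provided by Lemma~\ref{lem-top}. The packing $\mu_T$ is provided by Lemma~\ref{lem-ls}.

Suppose that $f_{t+1}$ and $\mu_{t+1}$ have been computed. We view $f_{t+1}$ as a table with $J=m_t^3$ columns. For each member $P$ of $\mu_{t+1}$, Lemma~\ref{lem-thin} gives a random set $X_P\subset P\times[J]$ which contains no occurrence of a pattern from $\A_t$. Each vertex $v$ chooses a column $j(v)$ which maximises
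\begin{equation}\label{eq-vote}
\sum_{P\ni v}\mu_{t+1}(P)\,\Pb\big((v,j)\in X_P\big).
\end{equation}
With $P^*:=\{v\in P:(v,j(v))\in X_P\}$, we define
\begin{equation}\label{eq-update}
f_t(v):=f_{t+1}(v)_{j(v)},\qquad \mu_t(P'):=\sum_P\mu_{t+1}(P)\,\Pb(P^*=P').
\end{equation}
The output is $(f_0,\mu_0)$.

\begin{remark}
One can think of \eqref{eq-vote} as a vote in which every member containing $v$ approves some of the columns of $v$. A member whose approval is overruled loses the vertex $v$. Only the law of $X_P$ is used, and so the algorithm is deterministic.
\end{remark}

\subsection{Statement of the results}

\begin{theorem}\label{thm-select}
There is an absolute constant $C_0$ with the following property. Let $G$ have maximal degree at most $\Delta$, where $\Delta\ge3$, and let $\A$ be a colouring problem on $G$ with $b$ colours such that $W_\lambda(\A)\le1$ for $\lambda=C_0\ln^3\Delta$. Then in $O(\log n\,\log^*(Ib))$ rounds the algorithm computes a colouring $f$ and a packing $\mu$ such that
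\begin{enumerate}
\item[(a)] $\mu$ has diameter $O(\log n)$ and $\rho$-covers $G$ with $\rho=1/(48\ln\Delta)$, and
\item[(b)] $f$ is $\A$-clean on every member of $\mu$.
\end{enumerate}
\end{theorem}

This is proved in Section~\ref{sec-analysis}. We apply it to the following rounding problem. A \emph{$(K,D)$-system}, where $K\le D$, consists of a finite set $V$ of \emph{variables} and a finite set of \emph{rows}. A row $v$ has a \emph{support} $S_v\subset V$ of size at most $K$ and a vector $a_v\in[-1,1]^V$ which vanishes outside $S_v$. Every variable lies in at most $D$ supports. The communication graph $G$ has vertex set $V$ and joins two variables if some support contains both. Each variable knows the rows whose supports contain it.

\begin{theorem}\label{thm-round}
There is an absolute constant $C_1$ with the following property. Let $0<\eps\le1/2$, $D\ge3$ and $K\ge L:=(\eps^{-1}\ln D)^{C_1}$. Given a $(K,D)$-system and $x\in[-1,1]^V$, one can deterministically compute, in $O((\log^* I+L)\log n)$ rounds, a vector $x'\in\{-1,1\}^V$ such that
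\[
|a_v\cdot(x'-x)|\le\eps K\qquad\text{for every row $v$.}
\]
\end{theorem}

Theorem~\ref{thm-round} is proved in Section~\ref{sec-round}, and Theorem~\ref{thm-main} is deduced from it in Section~\ref{sec-lll}.

\section{Analysis of the algorithm}\label{sec-analysis}

\subsection{The initial packing}

\begin{lemma}\label{lem-ls}
A packing of diameter $O(\log n)$ which $\frac12$-covers $G$ can be computed deterministically in $O(\log n)$ rounds.
\end{lemma}

\begin{proof}
We use the construction from \cite{LS}. Let $R:=\lceil\log_{4/3}(4n)\rceil$. For the vertices $z$ take independent non-negative integers $r'_z$ with $\Pb(r'_z\ge j)=(3/4)^j$, and put $r_z:=\min(r'_z,R)$. Let $z(v)$ be the least $z$ with $\dist(v,z)\le r_z$. We \emph{keep} $v$ if $\dist(v,z(v))<r_{z(v)}$, and we let $P_z$ be the set of kept vertices with $z(v)=z$.

If $u$ is adjacent to a kept vertex $v$ then $z(u)\le z(v)$. So adjacent kept vertices lie in the same set $P_z$, and a clique meets at most one of these sets. With $r'$ in place of $r$, a given vertex would be kept with probability $3/4$, because the geometric law has no memory. Also $r=r'$ with probability at least $3/4$. Hence each vertex is kept with probability at least $1/2$.

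Let $\mu(P)$ be the probability that $P=P_z$ for some $z$. This is a packing of diameter at most $2R$ which $\frac12$-covers $G$. Any $v\in P$ can compute $\mu(P)$ from its ball of radius $3R$.
\end{proof}

\subsection{Counting crowds}

Passing from $\A$ to $\A^{(m)}$ increases the slack exponentially.

\begin{lemma}\label{lem-count}
If $W_{6m^3}(\A)\le1$ then $W_{2^{m-1}}(\A^{(m)})\le1$.
\end{lemma}

\begin{proof}
A \emph{placed pattern} $\pi$ is a pattern $\sigma\in\A$ together with a column $j_v\in[J]$ for each $v\in\dom\sigma$. Put $|\pi|:=|\sigma|$ and $w(\pi):=(2/b)^{|\pi|}$, and write $v\in\pi$ if $v\in\dom\sigma$. For every $v$ we have
\[
\sum_{\pi\ni v}w(\pi)\,\me^{|\pi|}\le W_{2\me J}(\A)\le1.
\]
Call a set of placed patterns \emph{rooted at $v$} if it is empty, or if its domains form a connected hypergraph containing $v$. Let $F_s$ be the maximum over $v$ of the sum of $\prod_\pi w(\pi)$ over the sets which are rooted at $v$ and have at most $s$ elements. We claim that $F_s\le\me$ for all $s$.

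Clearly $F_0=1$. Take a set rooted at $v$ and remove the placed patterns which contain $v$. Each component of what remains is rooted at a vertex $u\ne v$ of a removed pattern, and different components have different roots. Thus, by induction,
\[
F_{s+1}\le\max_v\prod_{\pi\ni v}\big(1+w(\pi)F_s^{|\pi|-1}\big)\le\max_v\exp\Big(\sum_{\pi\ni v}w(\pi)\,\me^{|\pi|}\Big)\le\me.
\]

Now fix $v$. The sum which defines $W_{2^{m-1}}(\A^{(m)})$ at $v$ equals
\[
\sum_{S\ni v}2^{(m-1)|S|}\,\Pb(\text{a uniformly random table on $S$ has a crowd on $S$}).
\]
A set of placed patterns with disjoint cells, $k$ of them in total, occurs with probability $b^{-k}$. If $k\ge m|S|$ then $2^{(m-1)|S|}b^{-k}\le\frac12\prod_\pi w(\pi)$. By the claim, the sum is at most $(\me-1)/2<1$.
\end{proof}

We take $C\ge32$, so that $m_t\ge32$ and $6m_{t+1}^3\le2^{m_t-1}$ for all $t$.

\begin{lemma}\label{lem-top}
There is a colouring $f_T$ of $[I]$ which is $\A_T$-clean on $[I]$ for every family $\A$ of patterns with $b$ colours such that $W_{6m_0^3}(\A)\le1$.
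\end{lemma}

\begin{proof}
For each such family, Lemma~\ref{lem-count} and induction give $W_{6m_T^3}(\A_T)\le1$. So a uniformly random colouring of $[I]$ fails to be $\A_T$-clean with probability at most $I/(6m_T^3)$. There are at most $2^{(b+1)^I}$ families $\A$, and the union bound applies by the choice of $T$.
\end{proof}

\subsection{Thinning a table}

A table without crowds can be freed of occurrences by deleting few cells on average. The vote requires more, namely that every single vertex keeps many cells. Let
\[
\rho(m):=\Big(1-\frac1m\Big)\frac{\ln m-1}{\ln(\Delta m\ln m)}.
\]

\begin{lemma}\label{lem-thin}
Let $\A$ be a colouring problem on $G$, let $m\ge32$ and $J=m^3$, and let $y$ be a table which is $\A^{(m)}$-clean on $P$. Then there is a random set $X\subset P\times[J]$ which contains no occurrence and satisfies
\[
\E\,|X\cap(\{v\}\times[J])|\ge\rho(m)J\qquad\text{for every $v\in P$.}
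\]
\end{lemma}

\begin{proof}
Let $\omega\colon P\to(0,\infty)$, and give the cell $(v,j)$ the weight $\omega(v)$. By the minimax theorem, it is enough to find for every such $\omega$ one set $X$ without occurrences whose weight is at least $\rho(m)J\omega(P)$.

We first make the weights nearly constant on components. Let $Q:=\Delta\ln m$, and discard each vertex $v$ which has a neighbour in $P$ of weight greater than $Q\omega(v)$. Charging $v$ to that neighbour shows that the set $P'$ of remaining vertices has $\omega(P')\ge(1-1/\ln m)\,\omega(P)$. For $\theta>0$, let $U$ be the set of those $v\in P'$ for which
\[
\theta(mQ)^k\le\omega(v)<m\,\theta(mQ)^k\qquad\text{for some integer $k$.}
\]
By averaging over $\ln\theta$, we can choose $\theta$ so that $\omega(U)\ge\omega(P')\ln m/\ln(mQ)$. The weights of adjacent vertices of $U$ differ by a factor of at most $Q$, so these vertices have the same $k$. Hence on every connected subset of $U$ the weights differ by a factor of less than $m$.

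Take a maximal family of pairwise disjoint occurrences with supports in $U$, and let $X$ consist of the cells of $U\times[J]$ which this family does not use. By maximality, $X$ contains no occurrence. Split the family according to the components of the hypergraph of its supports. A part with vertex set $S$ is not a crowd, so it has fewer than $m|S|$ cells. Since $S$ is connected in $G$, these cells weigh at most $m^2\omega(S)$. Thus $X$ has weight at least $(J-m^2)\,\omega(U)\ge\rho(m)J\omega(P)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-select}}

Choose $C_0$ so that $C_0\ln^3\Delta\ge6m_0^3$. Then \eqref{eq-inv} holds for $t=T$ by Lemma~\ref{lem-top}. If it holds for $t+1$, then Lemma~\ref{lem-thin} applies to each member of $\mu_{t+1}$. A pattern from $\A_t$ which agrees with $f_t$ and has its domain in $P^*$ would give an occurrence in $X_P$. So \eqref{eq-inv} holds for $t$.

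Since $P^*\subset P$, the update \eqref{eq-update} preserves \eqref{eq-pack} and does not increase the diameter. In particular each of the $T$ steps takes $O(\log n)$ rounds.

The sum $\sum_{P'\ni v}\mu_t(P')$ is the maximum of \eqref{eq-vote} over $j$. It is at least the average over $j$, which is at least $\rho(m_t)\sum_{P\ni v}\mu_{t+1}(P)$. It remains to show that $\prod_{t\ge0}\rho(m_t)\ge1/(24\ln\Delta)$. The first factor satisfies
\[
\rho(m_0)\ge\frac14\cdot\frac{\ln m_0}{\ln\Delta+2\ln m_0}\ge\frac1{12\ln\Delta}.
\]
For $t\ge1$ we have $m_{t-1}/8\le\ln m_t\le m_{t-1}$, and so
\[
1-\rho(m_t)\le\frac1{m_t}+\frac{1+\ln\Delta+\ln\ln m_t}{\ln m_t}\le\frac{9\big(1+\ln(\Delta m_{t-1})\big)}{m_{t-1}}.
\]
As $m_t\ge2m_{t-1}$, the sum of these terms is $O(\ln(\Delta m_0)/m_0)$. This is at most $1/2$ if $C$ is large, and then $\prod_{t\ge1}\rho(m_t)\ge1/2$. \qed

\section{Rounding linear systems}\label{sec-round}

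\subsection{Some ideas behind the rounding}

We use Theorem~\ref{thm-select} to choose a vector $c\in(0,1]^V$. We then push $x$ repeatedly, so that the sum of $c_ix_i$ over each support grows and the products $a_v\cdot x$ hardly change. This cannot go on for long, and so most coordinates in each support must come close to $\pm1$. By duality, the only obstacle to a push is that on some set of variables $c$ is close to a quotient of two combinations of rows. After sampling, such a quotient has a short description. So the obstacle is an unlikely pattern, although possibly a very large one. The conditions on a push are linear, and therefore pushes found in the members of a packing can be averaged.

Fix a $(K,D)$-system and $\eps$ as in Theorem~\ref{thm-round}. The graph $G$ has maximal degree at most $\Delta:=D^2$. Let $\lambda$ and $\rho$ be as in Theorem~\ref{thm-select}, and put
\begin{gather*}
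\eta:=\frac{\eps\rho}8,\qquad \kappa:=\frac{32\ln D}\eta,\qquad b:=\lceil100\kappa\lambda\rceil,\qquad \delta:=\frac1{50b},\\
\beta:=\frac{\eps\delta\eta}{12},\qquad s:=\Big\lceil\frac{200}{\beta\delta}\Big\rceil,\qquad s':=\frac{s\delta}\beta.
\end{gather*}
These numbers and their inverses are bounded by a fixed power of $\eps^{-1}\ln D$. So for large $C_1$ we have
\begin{equation}\label{eq-K}
D\ge K\ge120\,\kappa s'\ln D\ge\max(50s',1/\beta).
\end{equation}
We write $v\ni i$ to mean $i\in S_v$.

\subsection{Predictable patterns}

A pattern $\sigma\colon S\to[b]$ with $S$ connected is \emph{predictable} if there are sets of rows $T_0\subset T$, and integers $p_v,q_v$ for $v\in T$ of absolute value at most $17s'$, such that
\begin{enumerate}
\item[(i)] the support of each row of $T$ meets $S$, and the supports of the rows of $T_0$ cover $S$,
\item[(ii)] $|T_0|\le9\kappa|S|/K$ and $|T|\le9\kappa s'|S|/K$, and
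\item[(iii)] for every $i\in S$ the denominator below is positive and
\[
\left|\frac{\sigma(i)}b-\frac{\sum_{v\in T,\,v\ni i}q_va_{vi}}{\sum_{v\in T,\,v\ni i}p_v}\right|<\frac1{2b}.
\]
\end{enumerate}
The family $\A$ of predictable patterns is a colouring problem on $G$.

\begin{lemma}\label{lem-predict}
We have $W_\lambda(\A)\le1$.
\end{lemma}

\begin{proof}
We count the predictable patterns of size $k$ whose domain contains a given variable $i$. By (iii), such a pattern is determined by $S$, $T$ and the integers $p_v,q_v$.

Join two rows if their supports contain equal or adjacent variables. This graph has maximal degree at most $K^2D^2\le D^4$. By (i), the set $T$ is connected in it and contains one of the at most $D$ rows through $i$. For each row of $T$ we record $p_v$, $q_v$ and whether it lies in $T_0$. There are at most $2(34s'+1)^2\le D^2$ possible records. With $r:=9\kappa s'k/K$, the number of choices of $T$ together with its records is at most
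\[
\sum_{1\le j\le r}D\,(\me D^6)^j\le D^{9r}\le2^k,
\]
where the last step uses \eqref{eq-K}. The supports of the rows of $T_0$ contain at most $9\kappa k$ variables, which leaves at most $(9\me\kappa)^k$ choices for $S$. So there are at most $(50\kappa)^k$ patterns, and $W_\lambda(\A)\le\sum_{k\ge1}(50\kappa\lambda/b)^k\le1$.
\end{proof}

\subsection{Finding a push}

\begin{lemma}\label{lem-push}
Let $f\colon V\to[b]$ be $\A$-clean on $F\subset V$, and let $c_i:=f(i)/b$. Then there is $h\in[-1,1]^V$ which vanishes outside $F$ and satisfies, for every row $v$,
\[
|a_v\cdot h|\le\beta K\qquad\text{and}\qquad\sum_{i\in S_v}c_ih_i\ge\delta\big(|S_v\cap F|-\eta K\big).
\]
\end{lemma}

\begin{proof}
Suppose that there is no such $h$. We will find a predictable restriction of $f$ to a subset of $F$.

\medskip\noindent\textbf{(Step 1)} By linear programming duality there are numbers $u_v\ge0$ and $w_v\in\mathbb R$ such that, with
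\[
\omega_i:=\sum_{v\ni i}u_v,\qquad\phi_i:=\sum_{v\ni i}w_va_{vi},\qquad\Omega:=\sum_{i\in F}\omega_i,
\]
we have
\begin{equation}\label{eq-dual}
\sum_{i\in F}|c_i\omega_i-\phi_i|+\beta K\sum_v|w_v|+\delta\eta K\sum_vu_v<\delta\Omega.
\end{equation}
Put $z_v:=u_v+(\beta/\delta)|w_v|$ and $\zeta_i:=\sum_{v\ni i}z_v$. Then \eqref{eq-dual} gives
\[
\sum_{i\in F}\zeta_i\le2\Omega\qquad\text{and}\qquad\sum_vz_v\le\frac\Omega{\eta K}.
\]
Call $i\in F$ \emph{good} if $\omega_i>0$, $|c_i\omega_i-\phi_i|\le4\delta\omega_i$ and $\zeta_i\le8\omega_i$. By Markov's inequality, the sum of $\omega_i$ over the good variables is at least $\Omega/2$.

\medskip\noindent\textbf{(Step 2)} We pass to a single scale. For each integer power $t$ of $2$, let $F_t$ be the set of good variables with $t\le\omega_i<2t$, and let $R_t$ be the set of rows with $t/D^2\le z_v\le16t$. A row lies in at most $1+\log_2(16D^2)\le8\ln D$ of the sets $R_t$, and $\sum_tt|F_t|\ge\Omega/4$. Therefore
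\[
\sum_t\sum_{v\in R_t}z_v\le\frac{8\,\Omega\ln D}{\eta K}\le\frac\kappa K\sum_tt|F_t|.
\]
So there is $t$ with $F_t\ne\emptyset$ and $\sum_{v\in R_t}z_v\le\kappa t|F_t|/K$. After rescaling $u$ and $w$ we may assume that $t=1$.

Let $i\in F_1$. Every row through $i$ has $z_v\le\zeta_i<16$. Hence the rows through $i$ which are not in $R_1$ contribute at most $1/D\le\beta$ to $\zeta_i$. Omitting them changes each of $\omega_i$ and $\phi_i$ by at most $\delta$.

\medskip\noindent\textbf{(Step 3)} We sample the rows, making all choices independently. Put each $v\in R_1$ into $T_0$ with probability $\min(1,z_v)$. For $v\in R_1$, round $su_v$ and $sw_v$ up or down to integers $p_v$ and $q_v$, preserving the expectations. These integers have absolute value at most $16s'+1\le17s'$. For the other rows let $p_v=q_v=0$. Let $T_1$ be the set of rows with $(p_v,q_v)\ne(0,0)$, and put
\[
\tilde\omega_i:=\frac1s\sum_{v\ni i}p_v,\qquad\tilde\phi_i:=\frac1s\sum_{v\ni i}q_va_{vi}.
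\]
Let $S$ be the set of those $i\in F_1$ which lie in the support of a row of $T_0$, and for which $\tilde\omega_i$ and $\tilde\phi_i$ are both within $\delta$ of their expectations.

A variable $i\in F_1$ is covered by $T_0$ with probability at least $1-\me^{-(1-\beta)}>1/2$. The rounding of a number has variance at most its absolute value. So $\tilde\omega_i$ and $\tilde\phi_i$ have variances at most $16\delta/(\beta s)\le0.08\,\delta^2$. By Chebyshev's inequality, $\E|S|\ge|F_1|/4$. On the other hand,
\[
\E\big(|T_0|+|T_1|/s'\big)\le2\sum_{v\in R_1}z_v\le\frac{2\kappa|F_1|}K\le\frac{8\kappa\,\E|S|}K.
\]
We may therefore fix an outcome with
\begin{equation}\label{eq-few}
|T_0|+|T_1|/s'<9\kappa|S|/K.
\end{equation}

Supports are cliques, so each of them meets at most one component of $G[S]$. Hence \eqref{eq-few} remains true if we replace $S$ by a suitable component, and keep in $T_0$ and $T_1$ only the rows whose supports meet it. Then (i) and (ii) hold with $T:=T_0\cup T_1$. For $i\in S$ we have $\tilde\omega_i\ge1-2\delta\ge1/2$ and
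\[
|c_i\tilde\omega_i-\tilde\phi_i|\le|c_i\omega_i-\phi_i|+2\delta+2\delta\le12\delta.
\]
Thus $|c_i-\tilde\phi_i/\tilde\omega_i|\le24\delta<1/(2b)$, which is (iii). So the restriction of $f$ to $S$ is predictable, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-round}}

By Lemma~\ref{lem-predict}, we can apply Theorem~\ref{thm-select} to $\A$. This gives $f$ and $\mu$. Let $c:=f/b$ and $\gamma:=\eps/4$. Call a variable \emph{free} if $|x_i|\le1-\gamma$.

We repeat the following step. Let $F$ be the current set of free variables. For each member $P$ of $\mu$, let $h^P$ be given by Lemma~\ref{lem-push} for the set $F\cap P$. Put $h:=\sum_P\mu(P)h^P$, and replace $x$ by $x+\gamma h$. One step takes $O(\log n)$ rounds.

By \eqref{eq-pack} we have $|h_i|\le1$, and so $x$ stays in $[-1,1]^V$. Only free variables move, and so $F$ never grows. Applying \eqref{eq-pack} to the clique $S_v$, and using that $\mu$ is $\rho$-covering, we obtain
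\[
|a_v\cdot h|\le\beta K\qquad\text{and}\qquad\sum_{i\in S_v}c_ih_i\ge\delta\big(\rho|S_v\cap F|-\eta K\big).
\]
So as long as $S_v$ contains at least $\eps K/4$ free variables, each step increases $\sum_{i\in S_v}c_ix_i$ by at least $\gamma\delta\eta K$. This sum lies in $[-K,K]$. Hence after $\lfloor2/(\gamma\delta\eta)\rfloor+1\le3/(\gamma\delta\eta)$ steps, every support contains fewer than $\eps K/4$ free variables. During these steps $a_v\cdot x$ changes by at most $3\beta K/(\delta\eta)=\eps K/4$.

Finally, we round each coordinate to a nearest element of $\{-1,1\}$. The free variables change $a_v\cdot x$ by at most $\eps K/4$, and the other variables change it by at most $\gamma K=\eps K/4$. For large $C_1$ both $b$ and the number of steps are at most $L$, which gives the stated number of rounds. \qed

\section{Distributed version of the Lov\'asz Local Lemma}\label{sec-lll}

In this section the implicit constants may depend on $d$. We fix the variables of an instance in stages. At any moment, $U$ denotes the set of vertices whose variables are not yet fixed, $H:=G^2[U]$, and $\Phi_v$ is the probability of $A_v$ given the values fixed so far.

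The unfixed variables of any one event lie in a single component of $H$. So if the components of $H$ have bounded size and $\me d^2\Phi_v\le1$ for all $v$, then by Theorem~\ref{thm-lll} each component can be completed by exhaustive search. This gives a solution in $O(1)$ further rounds, and we then say that we \emph{finish}.

\subsection{The freezing process}

Compute a proper colouring of $G^2$ with $d^2$ colours, which takes $O(\log^* I)$ rounds \cite{Linial}. Variables of the same colour have no event in common. Let
\[
\Lambda:=11d^7,\qquad Q:=2d^3,
\]
and suppose that $\Phi_v\le p$ for all $v$, where $p>0$. Call $v$ \emph{dangerous} if $\Phi_v>\Lambda p$.

The \emph{freezing process} has one step for each colour. In this step, a vertex $u\in U$ of that colour is skipped if $N[u]$ contains a dangerous vertex. Otherwise $\xi_u$ is given a \emph{safe} value, that is, a value which multiplies none of the numbers $\Phi_v$ by more than $Q$. Once $v$ is dangerous, $\Phi_v$ no longer changes. So at the end we have
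\begin{equation}\label{eq-loss}
\Phi_v\le Q\Lambda p=22d^{10}p\qquad\text{for all $v$,}
\end{equation}
and $N[u]$ contains a dangerous vertex for every $u$ which remains in $U$.

By Markov's inequality, the unsafe values of $\xi_u$ have probability at most $d/Q=1/(2d^2)$. Thus, if the value is drawn from the law of $\xi_u$ conditioned on being safe, then the expectation of the new $\Phi_v$ is at most $\alpha\Phi_v$, where
\[
\alpha:=\Big(1-\frac1{2d^2}\Big)^{-1},\qquad\alpha^{d^2}\le2.
\]
The \emph{random freezing process} draws all values in this way. We let each vertex draw in advance a finite-valued \emph{source}, which consists of one sample of its variable conditioned on each set of positive probability. The outcome at $u$ is then a function of the sources within distance $d^2$ of $u$ in the graph $H$ with which the process starts.

\begin{lemma}\label{lem-shatter}
Let $v$ be a vertex and let $t$ be a positive integer. After the random freezing process, $v$ lies in a component of $H$ with at least $td^4$ vertices with probability at most $2^{-t}$.
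\end{lemma}

\begin{proof}
Balls of radius $4$ in $G$ have at most $d^4$ vertices. So in such a component we can greedily choose $t$ vertices, starting with $v$, which are at pairwise distances at least $5$ in $G$ and form a connected set in $G^6$. In the closed neighbourhood of each of them choose a dangerous vertex. There are at most $(\me d^7)^t$ possibilities for the resulting set $Z$.

Fix one possibility. The events $A_z$, $z\in Z$, have disjoint sets of variables, so each step multiplies the expectation of $\prod_{z\in Z}\Phi_z$ by at most $\alpha^t$. At the end this expectation is at most $(2p)^t$. Hence all vertices of $Z$ are dangerous with probability at most $(2/\Lambda)^t$. Finally, $2\me d^7/\Lambda\le1/2$.
\end{proof}

\subsection{A quasi-polynomial criterion}

Let $M:=d^{C_2}$, where $C_2$ is a large absolute integer constant.

\begin{lemma}\label{lem-halve}
Suppose that we are given a family of sets $X\subset U$, each known to its elements, of diameter $O(1)$ in $G$ and with $|X|\ge M$. Suppose that every vertex lies in at most $M^2$ of them. Then the freezing process can be run deterministically, in $O(\log n\,\log^* I)$ rounds, so that at most half of each $X$ remains in $U$.
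\end{lemma}

\begin{proof}
Let $\Psi_X:=\sum_{u\in X}\sum_{v\in N[u]}\Phi_v$. Initially $\Psi_X\le dp|X|$.

Consider one step of the process, and a variable $\xi_u$ which is to be fixed in it. Each safe value determines a vector $(\Phi_v)_{v\in N[u]}$ in a space of dimension at most $d$. By Carath\'eodory's theorem, the mean of this vector over the safe values is also its mean under a law which gives positive probability to at most $d+1$ safe values. Call these values the \emph{candidates}. If all variables of the step are drawn from such laws, then the new value of $\Psi_X$ has expectation at most $\alpha\Psi_X$. Moreover, this new value is a constant plus a sum of at most $d^2|X|$ functions of single variables, each taking values in $[0,22d^{12}p]$.

We choose among the candidates in $d$ passes. A variable with only one candidate left takes it. In a pass, every other undecided variable either takes its first remaining candidate, or discards it and conditions its law accordingly. Encode these decisions by $1$ and $-1$, and let $x_u$ be the mean of the decision of $u$ under its current law. The conditional expectation of the new $\Psi_X$ is an affine function of the decisions. Its coefficients have absolute value at most $22d^{12}p$, and its value at $x$ is the expectation before the pass.

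Divide the linear part of this function by $22d^{12}p$, and split it into at most $2d^2|X|/M$ rows with at most $M$ variables each. Doing so for all $X$ gives a $(K,D)$-system with $K=M$ and $D=d^2M^2$. One round on its graph can be simulated by $O(1)$ rounds on $G$. Let $\eps:=1/(44d^{16})$. If $C_2$ is large then $K\ge(\eps^{-1}\ln D)^{C_1}$, and so we can make the decisions by Theorem~\ref{thm-round}. This changes the conditional expectation by at most
\[
\frac{2d^2|X|}M\cdot\eps M\cdot22d^{12}p=\frac{p|X|}{d^2}.
\]
The whole process has $d^3$ passes. So at its end
\[
\Psi_X\le\alpha^{d^2}\big(dp|X|+dp|X|\big)\le4dp|X|.
\]
Each vertex of $X$ which remains in $U$ contributes more than $\Lambda p$ to $\Psi_X$, and $4d/\Lambda\le1/2$.
\end{proof}

\begin{proposition}\label{prop-quasi}
There is an absolute constant $C_3$ such that, for every fixed $d\ge3$, instances with $p\le\exp(-C_3\ln^3d)$ can be solved deterministically in $O(\log n\,\log^* I)$ rounds.
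\end{proposition}

\begin{proof}
Let $\ell:=\lceil\log_2M\rceil$. Suppose that for some $r\le M$ all balls of radius $r$ in $H$ have at most $M$ vertices. Initially this holds for $r=1$. Then all balls of radius $2r$ have at most $M^2$ vertices, and every vertex lies in at most $M^2$ of them. Apply Lemma~\ref{lem-halve} $\ell$ times, each time to those balls of radius $2r$ in the current graph $H$ which have more than $M$ vertices. Balls only shrink when vertices leave $U$, so afterwards all balls of radius $2r$ have at most $M$ vertices.

After $\ell$ such doublings of $r$, the balls of radius $M$ have at most $M$ vertices, and hence so do the components of $H$. We have run the freezing process $\ell^2$ times, updating $p$ by \eqref{eq-loss} after each run. Thus $\Phi_v\le(22d^{10})^{\ell^2}p\le1/(\me d^2)$ if $C_3$ is large, and we can finish.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

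We first show that instances with $p\le d^{-29}$ can be solved deterministically in $O(\log n\,\log^* I)$ rounds. This implies (a). We run the random freezing process twice, and each time we choose the sources by Proposition~\ref{prop-quasi}. Let $R$ be an integer which is large in terms of $d$.

For the first run, let $B_v$ be the event that $v$ remains in $U$ and its ball of radius $R$ in the resulting graph $H$ has at least $R^4d^4$ vertices. By Lemma~\ref{lem-shatter} we have $\Pb(B_v)\le2^{-R^4}$. The event $B_v$ is determined by the sources within distance $2R+2d^2\le4R$ of $v$ in $G$. So the sources and the events $B_v$ form an instance on $G^{4R}$, whose closed neighbourhoods have at most $d^{4R}$ elements. For large $R$ we have
\[
2^{-R^4}\le\exp\big(-C_3(4R\ln d)^3\big).
\]
Hence Proposition~\ref{prop-quasi} finds sources for which no $B_v$ occurs. We run the process with these sources and call the resulting graph $H_1$. Its balls of radius $R$ have fewer than $R^4d^4$ vertices.

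For the second run, let $t:=\lfloor R/(2d^4)\rfloor$. For $v\in V(H_1)$, let $B'_v$ be the event that after this run $v$ lies in a component of $H$ with at least $td^4$ vertices. Then $\Pb(B'_v)\le2^{-t}$, and $B'_v$ is determined by the new sources within distance $td^4+d^2\le R$ of $v$ in $H_1$. This gives an instance on $H_1^R$, whose closed neighbourhoods have at most $R^4d^4$ elements. For large $R$ we have
\[
2^{-t}\le\exp\big(-C_3\ln^3(R^4d^4)\big),
\]
and so Proposition~\ref{prop-quasi} applies again. After the second run the components of $H$ have bounded size. By \eqref{eq-loss} we have $\Phi_v\le(22d^{10})^2d^{-29}\le1/(\me d^2)$, and we can finish.

To prove (b), run the random freezing process once with truly random sources. This takes $O(\log^* n)$ rounds. By Lemma~\ref{lem-shatter} with $t=\lceil2\log_2n\rceil$, with probability at least $1-1/n$ all components of $H$ have fewer than $td^4$ vertices. By \eqref{eq-loss}, all $v$ now satisfy $\Phi_v\le22d^{10}d^{-42}\le d^{-29}$. In particular, the events all of whose variables are fixed do not occur.

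Regard the fixed variables as constants, and delete the edges of $G$ which have no end in $U$. We obtain an instance with the same $d$ and with $p\le d^{-29}$, whose components have $O(\log n)$ vertices. The deterministic algorithm solves it in $O(\log\log n\,\log^* I)=O(\log\log n\,\log^* n)$ rounds. \qed

\begin{remark}
Apart from the additive cost of colouring $G^2$, the iterated logarithm enters only through the number $T$ of votes in Section~\ref{subsec-alg}. A version of Theorem~\ref{thm-select} with $O(\log n+\log^* I)$ rounds, for fixed $\Delta$ and $b$, would therefore prove the conjecture of Chang and Pettie exactly.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{Beck} J. Beck, An algorithmic approach to the Lov\'asz local lemma. I, \emph{Random Structures Algorithms} 2 (1991), 343--365.
\bibitem{BF} J. Beck and T. Fiala, ``Integer-making'' theorems, \emph{Discrete Appl. Math.} 3 (1981), 1--8.
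\bibitem{BY} A. Bernshteyn and J. Yu, Borel Local Lemma: arbitrary random variables and limited exponential growth, arXiv:2412.11571.
\bibitem{Brandt} S. Brandt, O. Fischer, J. Hirvonen, B. Keller, T. Lempi\"ainen, J. Rybicki, J. Suomela and J. Uitto, A lower bound for the distributed Lov\'asz local lemma, \emph{STOC} 2016.
\bibitem{CKP} Y.-J. Chang, T. Kopelowitz and S. Pettie, An exponential separation between randomized and deterministic complexity in the LOCAL model, \emph{SIAM J. Comput.} 48 (2019), 122--143.
\bibitem{CP} Y.-J. Chang and S. Pettie, A time hierarchy theorem for the LOCAL model, \emph{SIAM J. Comput.} 48 (2019), 33--69.
\bibitem{CPS} K.-M. Chung, S. Pettie and H.-H. Su, Distributed algorithms for the Lov\'asz local lemma and graph coloring, \emph{Distrib. Comput.} 30 (2017), 261--280.
\bibitem{CGMPT} E. Cs\'oka, \L. Grabowski, A. M\'ath\'e, O. Pikhurko and K. Tyros, Moser--Tardos Algorithm with small number of random bits, arXiv:2203.05888.
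\bibitem{EL} P. Erd\H os and L. Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in \emph{Infinite and Finite Sets}, North-Holland, 1975, 609--627.
\bibitem{FG} M. Fischer and M. Ghaffari, Sublogarithmic distributed algorithms for Lov\'asz local lemma, and the complexity hierarchy, \emph{DISC} 2017.
\bibitem{Flin} M. Flin, M. Ghaffari, M. M. Halld\'orsson, Y. Maus and A. Nolin, LOCAL LLL in $\mathrm{poly}(\log\log n)$ rounds, arXiv:2610.17133.
\bibitem{GG} M. Ghaffari and C. Grunau, Near-optimal deterministic network decomposition and ruling set, and improved MIS, \emph{FOCS} 2024.
\bibitem{GHMN} M. Ghaffari, M. M. Halld\'orsson, Y. Maus and A. Nolin, Robust shattering arguments, arXiv:2606.27847.
\bibitem{KMW} F. Kuhn, T. Moscibroda and R. Wattenhofer, The price of being near-sighted, \emph{SODA} 2006.
\bibitem{Linial} N. Linial, Locality in distributed graph algorithms, \emph{SIAM J. Comput.} 21 (1992), 193--201.
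\bibitem{LS} N. Linial and M. Saks, Low diameter graph decompositions, \emph{Combinatorica} 13 (1993), 441--454.
\bibitem{MR} M. Molloy and B. Reed, Further algorithmic aspects of the local lemma, \emph{STOC} 1998.
\bibitem{MT} R. A. Moser and G. Tardos, A constructive proof of the general Lov\'asz local lemma, \emph{J. ACM} 57 (2010), Art.~11.
\bibitem{RG} V. Rozho\v n and M. Ghaffari, Polylogarithmic-time deterministic network decomposition and distributed derandomization, \emph{STOC} 2020.
\bibitem{Spencer} J. Spencer, Asymptotic lower bounds for Ramsey functions, \emph{Discrete Math.} 20 (1977), 69--76.
\end{thebibliography}

\end{document}
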